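\documentclass[12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gC}{\mathfrak{g}_{\C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\title[First integrals of the $n$-body problem]{Meromorphic first integrals of the $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$n$-body problem, first integrals, Bruns' theorem, monodromy, coalescence}
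\subjclass[2020]{70F10, 37J30, 34M35, 32U40}

\begin{document}

\begin{abstract}
We prove that every meromorphic first integral of the $n$-body problem, in the plane or in space, is a function of the classical ones, for all $n\geq3$ and all positive masses. No new integral appears on any level of energy and angular momentum either, except for three bodies in space with zero angular momentum, whose plane of motion is conserved. The proof regards complex time as a sphere punctured at the collision times, and makes these punctures coalesce. We draw consequences for Bruns' theorem, Liouville integrability and Coulomb systems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the meromorphic first integrals of the Newtonian $n$-body problem in dimension $2$ and $3$, for every $n\geq3$ and every choice of positive masses. They are the meromorphic functions of the energy, the angular momentum and the integrals of the centre of mass (Theorem~\ref{thfull}). The integrals may depend on time and on the mutual distances, and they may have arbitrary singularities at collisions and at infinity. We also treat each level of energy and angular momentum separately (Theorem~\ref{thlevel}).

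We first describe the course of the proof, then compare the result with earlier work.

Continuing the solutions along closed loops of complex time defines transformations of the phase space that preserve all first integrals (Section~\ref{secmonodromy}). After a change of scale, every level contains motions that are nearly free. For a free motion, time ranges over a sphere with $n(n-1)$ finite punctures, the complex collision times. The next step resembles the coalescence strategy by which Cousin and Moussard \cite{CM} classified the finite braid group orbits of affine representations: one gathers punctures, and draws constraints on the whole problem from spheres with few punctures. Here, suitable loops see only two or four punctures at leading order, and their monodromy is approximated by explicit vector fields (Section~\ref{secfew}). When two of the four punctures merge, the corresponding field acquires a pole. The directions of these poles show that the fields generate a Lie algebra which remains transitive after any finite number of linear conditions is imposed (Section~\ref{seccoal}). A compactness argument for positive currents then excludes invariant hypersurfaces for the true system (Section~\ref{seclimit}). Section~\ref{secappli} contains the applications.

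The problem goes back to Bruns \cite{Bruns}, who treated algebraic integrals; a complete proof for $n$ bodies is in \cite{JT}. Painlev\'e \cite{Painleve} treated integrals that are algebraic in the velocities, and Poincar\'e \cite{Poincare} integrals that depend analytically on small masses. For fixed masses and meromorphic integrals, the main tools have been the theories of Ziglin \cite{Ziglin} and Morales--Ramis \cite{MR}, applied along homographic solutions. Non-integrability of the planar three-body problem, and then the absence of even one further integral, were obtained in this way \cite{Tsy1,BW,Tsy2,MS}. The paper \cite{MS} also deals with equal masses. For arbitrary $n$ and arbitrary masses, the strongest result we know is due to Maciejewski, Przybylska and Combot \cite{MPC}: the planar problem is not completely integrable on any level, except possibly when the energy and the angular momentum both vanish.

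This leaves room for further integrals, provided there are too few of them to integrate the system. To our knowledge, they had not been excluded for $n\geq4$ and arbitrary masses. Doing so along homographic solutions requires information on all the Hessian eigenvalues of a central configuration. Our proof uses no central configuration, and it also covers the level left open in \cite{MPC}. On the other hand, the Galoisian results apply to functions defined only near one complex solution, whereas our functions are defined on a whole complex level. We make no claim about real analytic integrals defined on the real phase space only.

Several ingredients have predecessors. Obstructing single-valued integrals by the branching of perturbed solutions is an idea of Kozlov \cite[Ch.~VII]{Kozlov}, who assumes that the integrals are analytic in the small parameter. We have no such control, and Section~\ref{seclimit} replaces it. The translations of Section~\ref{sectwo} come from the logarithmic term in Chazy's asymptotics \cite{Chazy,DMMY}. Flows obtained as limits of holonomy maps are familiar from \cite{Nakai,LR}.

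\section{Statement of the main results}

\subsection{Preliminaries: the complex phase space and its levels}\label{secprelim}

Fix $n\geq3$, $d\in\{2,3\}$ and masses $m_1,\dots,m_n>0$ with sum $m$. For each pair of bodies $e=ij$, fix a coupling constant $\kappa_e\in\C^*$. Newton's problem is the case $\kappa_{ij}=m_im_j$.

We write $x\cdot y$ for the standard \emph{bilinear} scalar product of $\C^d$. Set
\[E=\Big\{q\in(\C^d)^n\ \Big|\ \sum m_iq_i=0\Big\},\qquad \ps{q}{q'}=\sum m_i\,q_i\cdot q'_i,\]
and let $D=d(n-1)$ and $D_0=d(d-1)/2$ be the dimensions of $E$ and $\Lambda^2\C^d$. For $e=ij$, put $q_e=q_i-q_j$. For $x\in\C^d$, define $G_e(x)\in E$ by $\ps{G_e(x)}{q}=x\cdot q_e$. Its components of index $i$ and $j$ are $x/m_i$ and $-x/m_j$, and the others vanish.

The configuration space is
\[Q=\{(q,(r_e)_e)\mid q\in E,\ r_e^2=q_e\cdot q_e\neq0\text{ for all }e\}.\]
It is a finite covering of a Zariski open subset of $E$. It is connected, because the polynomials $q_e\cdot q_e$ are squarefree and pairwise coprime. We usually omit $(r_e)$ from the notation. In the frame of the centre of mass, the motion is governed by the holomorphic system on $Q\times E$
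\begin{equation}\label{eqnewton}
\dot q=v,\qquad \dot v=\sum_e\kappa_e\,w^e(q),\qquad\text{where } w^e(q)=-\frac{G_e(q_e)}{r_e^3}.
\end{equation}
It preserves the energy and the angular momentum,
\[H=\tfrac12\ps vv-\sum_e\frac{\kappa_e}{r_e},\qquad C(q,v)=\sum_im_i\,q_i\wedge v_i.\]
For $h\in\C$ and $c\in\Lambda^2\C^d$, the \emph{level} $N(h,c)$ is the set of points at which $H=h$, $C=c$, and $(H,C)$ is a submersion.

The kernel of $C(q,\cdot)$ is the orthogonal of the space $\mathfrak{so}_d(\C)\,q$ of infinitesimal rotations of $q$. Hence, for $q\neq0$, the map $C(q,\cdot)$ is onto, unless $d=3$ and the $q_i$ are collinear, in which case it has rank $2$.

\begin{lemma}\label{lemconnected}
Every level is a nonempty connected complex manifold.
\end{lemma}
\begin{proof}
The level is a smooth variety of pure dimension $2D-D_0-1$. The kernel of $C(q,\cdot)$ contains the non-isotropic vector $G_e(q_e)$. So the fibres of $N(h,c)\to Q$ have dimension at most $D-D_0-1$, except over the collinear configurations of $\C^3$, where the bound is $D-3$. These configurations depend on $n+1$ parameters, and $(n+1)+(D-3)<2D-4$. Therefore each component of $N(h,c)$ dominates $Q$.

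For generic $q$, the form $\ps vv$ is nondegenerate on the kernel of $C(q,\cdot)$, since this holds for real $q$. Its rank is then $D-D_0\geq3$, so the equations $H=h$, $C=c$ define an irreducible quadric in $v$. The smooth points of this quadric belong to $N(h,c)$. Thus there is exactly one component.
\end{proof}

\subsection{Description of the monodromy}\label{secmonodromy}

Let $x\in N(h,c)$, and let $\gamma$ be a loop in $\C$, based at $0$, along which the solution with initial value $x$ can be continued in $Q\times E$. The nearby solutions can be continued too. Sending their initial values to their final values defines a germ of biholomorphism $g_\gamma$ at $x$, which we call a \emph{monodromy germ}. It preserves $H$, $C$ and the vector field $\Xi$ of \eqref{eqnewton}.

\begin{definition}
A \emph{hypersurface} is a closed analytic subset of pure codimension one. A hypersurface $Y\subset N(h,c)$ is \emph{invariant} if $g_\gamma^{-1}(Y)=Y$, as germs, for every monodromy germ $g_\gamma$. A \emph{first integral on $N(h,c)$} is a meromorphic function $F$ on $N(h,c)\times\C$ such that $(\Xi+\partial_t)F=0$.
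\end{definition}

In a flow box of $\Xi+\partial_t$, a first integral $F$ does not depend on the flow variable. Hence $F_0=F(\cdot,0)$ is a well defined meromorphic function, and $F_0\circ g_\gamma=F_0$ for all monodromy germs.

\subsection{Main statements}

Sections~\ref{secfew} to~\ref{seclimit} are devoted to the following result.

\begin{theorem}\label{thhyp}
If $(n,d,c)\neq(3,3,0)$, then $N(h,c)$ contains a nonempty open set that meets no invariant hypersurface.
\end{theorem}

\begin{theorem}\label{thlevel}
If $(n,d,c)\neq(3,3,0)$, then every first integral on $N(h,c)$ is constant.
\end{theorem}
\begin{proof}
Choose a point $x$ of the open set of Theorem~\ref{thhyp} at which $F_0$ is holomorphic. If $F_0$ were not constant, the zeros of $F_0-F_0(x)$ would form an invariant hypersurface through $x$. So $F_0$ is constant. Then $F$ is constant near $t=0$, hence everywhere by Lemma~\ref{lemconnected}.
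\end{proof}

\begin{rem}
The exception is necessary. Three non-collinear bodies with $C=0$ have their velocities in their own plane, so this plane is conserved. Once a nondegenerate plane is fixed, the case $d=2$ of the theorem applies.
\end{rem}

We now restore the position $z$ and the velocity $\dot z$ of the centre of mass. The extended phase space is $\M=Q\times E\times\C^d\times\C^d\times\C$, and the \emph{classical integrals} are the components of
\[I=(H,\ C,\ \dot z,\ z-t\dot z):\M\longrightarrow\C^{1+D_0+2d}.\]
There are six of them in the plane and ten in space. The next statement is proved in Section~\ref{secbruns}.

\begin{theorem}\label{thfull}
Let $n\geq3$ and $d\in\{2,3\}$. Every meromorphic first integral of the $n$-body problem on $\M$ has the form $\Phi\circ I$, with $\Phi$ meromorphic on $\C^{1+D_0+2d}$.
\end{theorem}

\section{Case of two and four punctures}\label{secfew}

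Until the end of Section~\ref{seclimit}, we fix $(h,c)$ with $(n,d,c)\neq(3,3,0)$.

\subsection{Free motions}

Let $\eps>0$. Replacing $(q,r,v,t)$ by $(\eps q,\eps r,v/\eps,\eps^2t)$ turns \eqref{eqnewton} into
\begin{equation}\label{eqeps}
\dot q=v,\qquad \dot v=\eps\sum_e\kappa_e\,w^e(q),
\end{equation}
and identifies $N(h,c)$, together with its monodromy germs, with the level $N_\eps$ of \eqref{eqeps} defined by
\[\tfrac12\ps vv-\eps\sum_e\frac{\kappa_e}{r_e}=\eps^2h,\qquad C=c.\]
At $\eps=0$ the solutions are the free motions $q(t)=a+tv$. Let
\[S=\{v\in E\smallsetminus\{0\}\mid\ps vv=0\},\qquad A_v=\{a\in E\mid C(a,v)=c\}.\]
The cone $S$ is smooth and irreducible. Let $N_0$ be the set of pairs $(a,v)$ such that $v\in S$, the $v_i$ are not collinear, and $a\in A_v$. It is a bundle of affine spaces over a Zariski open subset of $S$, so it is irreducible. The map $(\ps vv,C)$ is a submersion at its points.

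If $v_e\cdot v_e\neq0$, we denote by $\rho_e$ a square root of this number. The \emph{punctures} of the pair $e$ are its collision times, that is, the two roots $t$ of $(a_e+tv_e)\cdot(a_e+tv_e)$.

In a nondegenerate plane we shall use isotropic vectors $u_+,u_-$ with $u_+\cdot u_-=1$, and write $x=x^+u_++x^-u_-$. Taking $u_+\wedge u_-$ as a basis of the bivectors, we have
\[x\cdot y=x^+y^-+x^-y^+,\qquad x\wedge y=x^+y^--x^-y^+.\]

\begin{definition}\label{defgeneral}
A point $(a,v)\in N_0$ is \emph{general} if:
\begin{enumerate}
\item $v_i\cdot v_i$, $v_{ij}\cdot v_{ij}$ and $v_j\cdot v_{ij}$ are nonzero for all $i\neq j$;
\item any two of the $v_i$ span a nondegenerate plane;
\item the $v_i$ span $\C^d$ if $(n,d)\neq(3,3)$, and $c\wedge v_i\neq0$ for all $i$ if $(n,d)=(3,3)$;
\item the $n(n-1)$ punctures are distinct and nonzero.
\end{enumerate}
\end{definition}

\begin{lemma}
General points exist.
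\end{lemma}
\begin{proof}
The conditions are Zariski open, so it suffices to satisfy each of them somewhere. Take first $v$ planar, that is, with all $v_i\in\C^2\subset\C^d$. The quadratic forms in (1) and the forms $v_i\wedge v_j$ are nonzero and have nontrivial real zeros. So they are not multiples of the definite form $\ps vv$, and (1) and (2) hold for some planar $v\in S$. For $d=3$, condition (3) is ensured by the non-vanishing of linear forms or of the irreducible cubic $v_1\wedge v_2\wedge v_3$, none of which is divisible by $\ps vv$.

For (4), fix a planar $v\in S$ satisfying (1) and (2). If $b\in E$ is planar, the punctures of $(b,v)$ are the linear forms $-b_e^\pm/v_e^\pm$. The difference of two of them is a nonzero translation invariant form in at most four of the $b_i^\pm$. The translation invariant form $C(b,v)$ involves all $2n\geq6$ of these coordinates. Hence some $b$ with $C(b,v)=0$ has distinct punctures. For any $a\in A_v$ and large $s$, the punctures of $(a+sb,v)$ are then distinct. Adding a multiple of $v$ to $a$ makes them nonzero.
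\end{proof}

\subsection{Limit fields}

Fix a general point $x_0\in N_0$ and determinations of the $r_e$ and $\rho_e$ near it. Choose holomorphic functions $y=(y_1,\dots,y_\ell)$ that complete $(\ps vv,C)$ to a coordinate system near $x_0$. For all small $\eps\geq0$, they identify an open subset of $N_\eps$ with a neighbourhood of a fixed closed ball $\overline B\subset\C^\ell$, and this identification depends analytically on $\eps$. We take $B$ so small that the points of $\overline B\subset N_0$ are general, and that their punctures stay inside fixed disjoint small discs not containing $0$.

Let $\gamma$ be a loop based at $0$ that avoids these discs, and along which every $r_e(a+tv)$ returns to its initial value. For $\eps$ small, it defines a monodromy map $g_{\gamma,\eps}:B\to\C^\ell$ of \eqref{eqeps}, analytic in $\eps$ and equal to the identity at $\eps=0$.

\begin{definition}
A holomorphic vector field $X$ on $B$ is a \emph{limit field} if, for some such loop $\gamma$ and some integer $p\geq1$, we have
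\[g_{\gamma,\eps}(y)=y+\eps^pX(y)+O(\eps^{p+1})\]
uniformly on $B$. We denote by $\g$ the real Lie algebra generated by the limit fields, and by $\gC$ its complex span.
\end{definition}

We shall compute such expansions in the ambient coordinates $(a,v)$. By conservation of energy and angular momentum, the leading term is tangent to $N_0$, and its restriction to $N_0$ is then a limit field.

Let $T_0=(v,0)$ be the vector field of the free motion. The map $g_{\gamma,\eps}$ preserves the vector field of \eqref{eqeps}, which is $T_0+O(\eps)$. The terms of order $\eps^p$ in this identity give
\begin{equation}\label{eqcommute}
[T_0,\gC]=0.
\end{equation}

It is convenient to regard the numbers $\eps_e=\eps\kappa_e$ as independent parameters. The solution with initial value $(a,v)$ is
\[q(t)=a+tv+\sum_e\eps_e\,\eta^e(t)+\cdots,\qquad \eta^e(t)=\int_0^t(t-s)\,w^e(a+sv)\,ds.\]
For $e\neq e'$, the coefficient of $\eps_e\eps_{e'}$ in $\ddot q$ is
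\begin{equation}\label{eqmixed}
\Omega(t)=dw^e\big(\eta^{e'}(t)\big)+dw^{e'}\big(\eta^e(t)\big),
\end{equation}
the differentials being taken at $a+tv$.

Each loop that we use lies in a topological disc containing exactly two punctures. All the other punctures are thus gathered with $\infty$ in the complementary disc, as in the induced representations of \cite[\S4.1]{CM}.

\subsection{Two punctures: translations}\label{sectwo}

Set $T_e=\big(G_e(v_e)/\rho_e^3,\,0\big)$. This field is tangent to the fibres $A_v$ and constant on each of them.

\begin{lemma}\label{lemtransl}
The fields $T_e$ belong to $\gC$, and they span the tangent spaces to the fibres $A_v$ on $B$. Moreover,
\begin{equation}\label{eqT0}
m\,T_0=\sum_{i<j}m_im_j\,\rho_{ij}^3\,T_{ij}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\gamma$ bound a disc that contains the two punctures of $e$ and no other. The other pairs do not contribute at first order, so the monodromy is
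\[(a,v)\longmapsto(a,v)+\eps\kappa_e\Big(-\int_\gamma t\,w^e\,dt,\ \int_\gamma w^e\,dt\Big)+O(\eps^2).\]
At infinity, $w^e(a+tv)=\pm G_e(v_e)/(\rho_e^3t^2)+O(t^{-3})$. So one of the two fields $\pm2\pi\sqrt{-1}\,\kappa_eT_e$ is a limit field.

Let $\zeta\in E$ be orthogonal to all $G_e(v_e)$. Then $v_e\cdot\zeta_e=0$ for all $e$, whence $v_{i1}\cdot\zeta_{j1}+v_{j1}\cdot\zeta_{i1}=0$ for all $i,j$. So there is $L\in\mathfrak{so}_d(\C)$ with $Lv_{i1}=\zeta_{i1}$ on a maximal independent subfamily of the $v_{i1}$. If $(n,d)=(3,3)$, this subfamily is $(v_{21},v_{31})$. Otherwise it is a basis of $\C^d$, to which every $\zeta_{j1}-Lv_{j1}$ is orthogonal. In both cases $\zeta=Lv$. Hence the $G_e(v_e)$ span the orthogonal of $\mathfrak{so}_d(\C)\,v$, which is the direction of $A_v$.

Finally, \eqref{eqT0} is the identity $mv_i=\sum_jm_j(v_i-v_j)$.
\end{proof}

\begin{lemma}\label{lemindep}
The constant $1$ and the functions $\rho_e^3$ are linearly independent over $\C$ on any nonempty open subset of $S$ on which they are defined.
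\end{lemma}
\begin{proof}
Fix $e=ij$. We construct a planar point of $S$. Choose nonzero numbers $v_l^+$ with $\sum m_lv_l^+=0$, pairwise distinct except that $v_i^+=v_j^+$. The form $\sum m_lv_l^+v_l^-$ involves all the $v^-_l$, so it is not proportional to a difference of two of them. We may therefore choose pairwise distinct $v_l^-$ with $\sum m_lv_l^-=\sum m_lv_l^+v_l^-=0$.

At this point, $v_e\cdot v_e$ vanishes with nonzero differential on $S$, and no other $v_{e'}\cdot v_{e'}$ vanishes. A small loop around this zero locus changes the sign of $\rho_e$ only. By analytic continuation in $S$, the coefficient of $\rho_e^3$ in any linear relation is zero.
\end{proof}

\subsection{Four punctures: changes of velocity}\label{secfour}

Let $e=ij$ and $e'=ik$ be two distinct pairs with a common body, and let $v$ be the velocity of a point of $B$. Denote by $A_v^{e,e'}$ the set of $a\in A_v$ for which the four punctures of $e$ and $e'$ are distinct and nonzero. It is a nonempty Zariski open subset of $A_v$, hence connected and dense.

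For $a\in A_v^{e,e'}$, a \emph{fork} consists of two simple arcs, going from $0$ to a puncture of $e$ and to a puncture of $e'$, that meet only at $0$ and avoid the two remaining punctures of $e$ and $e'$. Let $\alpha$ and $\alpha'$ be the loops that follow these arcs, turn once around the endpoint, and come back. With $\Omega$ as in \eqref{eqmixed}, we integrate along the Pochhammer loop:
\[Z(a,v)=\int_\gamma\Omega(t)\,dt\ \in E,\qquad\gamma=\alpha\,\alpha'\alpha^{-1}\alpha'^{-1}.\]
This integral involves only the pairs $e$ and $e'$. It continues analytically along every path in $A_v^{e,e'}$, the fork being carried along by isotopy.

\begin{lemma}\label{lemfork}
For every fork at a point of $B$, there is a limit field whose $v$-component is $\kappa_e\kappa_{e'}Z$.
\end{lemma}
\begin{proof}
Moving the arcs off the punctures of the other pairs does not change $Z$. After an isotopy, $\gamma$ avoids the small discs, and lies in a topological disc containing two of them and disjoint from the others. Being a commutator, $\gamma$ brings every $r_e$ back to its initial value.

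If $\eps_e=0$, the punctures of $e$ are not singular for the equation, and $\gamma$ is contractible in the complement of the remaining ones. So the monodromy is the identity, as long as the other parameters are small. The same holds if $\eps_{e'}=0$. Hence $g_\gamma-\mathrm{id}$ is divisible by $\eps_e\eps_{e'}$. By \eqref{eqmixed}, the $v$-component of the coefficient of $\eps_e\eps_{e'}$ is $Z$.
\end{proof}

\section{Coalescence and constraints on the limit fields}\label{seccoal}

In Sections~\ref{secpole} and~\ref{secdirections}, $v$ is the velocity of a point of $B$.

\subsection{Merging two punctures}\label{secpole}

\begin{definition}\label{defadm}
Let $e=ij$ and $e'=ik$ be distinct. Let $\xi,\xi'\in\C^d$ be isotropic, and put $\nu=\xi\cdot v_e$ and $\nu'=\xi'\cdot v_{e'}$. The tuple $(e,e',\xi,\xi')$ is \emph{admissible} if
\[\xi\cdot\xi'\neq0,\qquad\nu\nu'\neq0,\qquad\nu/\rho_e^2\neq\nu'/\rho_{e'}^2,\]
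and if some $a\in A_v$ satisfies $a_e=\xi$ and $a_{e'}=\xi'$.
\end{definition}

For such an $a$, the punctures of $e$ are $0$ and $-2\nu/\rho_e^2$, and those of $e'$ are $0$ and $-2\nu'/\rho_{e'}^2$. So exactly two of the four have merged.

\begin{proposition}\label{proppole}
Let $(e,e',\xi,\xi')$ be admissible. There are a path $a(s)\in A_v^{e,e'}$, $0<s\leq1$, with a limit in $A_v$ as $s\to0$, a continuous family of forks, and numbers $\delta(s)\to0$, with the following property. For any continuous determination of $r_e$ and $r_{e'}$,
\[\lim_{s\to0}\delta(s)\,Z(a(s),v)=K\Big(\frac{G_e(\xi)}{\nu}-\frac{G_{e'}(\xi')}{\nu'}\Big)\quad\text{with }K\neq0.\]
\end{proposition}
\begin{proof}
\emph{The contour.} Take $a$ as in Definition~\ref{defadm}, and add to it a multiple of $v$ so that no puncture of $e$ or $e'$ is $0$. Approach this point along a short real segment $a(s)$ in a complex line meeting $A_v^{e,e'}$. The punctures $\tau$ of $e$ and $\tau'$ of $e'$ that merge are simple roots, so they are analytic in $s$. Put $\delta=\tau'-\tau$; its argument has a limit. In this proof we write $\xi=q_e(\tau)$, $\xi'=q_{e'}(\tau')$, and define $\nu,\nu'$ accordingly. These quantities tend to the given ones.

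Let $\Delta$ be a disc of small fixed radius centred at $\tau$, and let $b\in\partial\Delta$ lie on the ray from $\tau$ opposite to $\tau'$. The first arc of the fork goes from $0$ to $b$ outside $\Delta$, then radially to $\tau$. The second goes from $0$ to the other puncture of $e'$, outside $\Delta$. We choose the arcs so that they converge as $s\to0$.

Inside $\Delta$, the loop $\alpha$ is a loop $\alpha_0$ based at $b$, made of a radial segment, the circle $|t-\tau|=|\delta|/2$, and the segment reversed. On $\alpha_0$ we have
\begin{equation}\label{eqcomp}
|\delta|/2\leq|t-\tau|\leq|t-\tau'|\leq3|t-\tau|.
\end{equation}
To continue $\eta^e$, one may replace $\alpha_0$ by $\partial\Delta$. To continue $\eta^{e'}$, one may replace it by a constant loop. Hence, on the part of $\gamma$ outside $\Delta$, these functions and their derivatives remain bounded as $s\to0$. This part contributes $O(1)$ to $Z$.

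\emph{The integrand.} On $\Delta$ we have $r_e^2=2\nu(t-\tau)+\rho_e^2(t-\tau)^2$. Let $\sigma$ be the square root of $2\nu(t-\tau)$ such that $r_e=\sigma(1+O(t-\tau))$, and put $G=G_e(\xi)$. Then
\begin{align*}
w^e&=-\sigma^{-3}\big(G+O(t-\tau)\big),\\
dw^e(\zeta)&=\sigma^{-5}\big(3\ps G\zeta\,G+O(|t-\tau|\,|\zeta|)\big).
\end{align*}
Since $\ddot\sigma=-\nu^2\sigma^{-3}$, integrating the Puiseux series of $w^e$ twice gives
\[\eta^e=P+\sigma\big(G/\nu^2+O(t-\tau)\big),\]
where $P$ is an affine function of $t$. It is bounded as $s\to0$, because $\eta^e$ and $\dot\eta^e$ are bounded at $b$. Define $\sigma'$, $G'$ and $P'$ in the same way for $e'$, and put $\mu=\ps G{G'}=\xi\cdot\xi'/m_i$. By \eqref{eqcomp}, on each passage along $\alpha_0$,
\[\Omega=3\mu\Big(\frac{\sigma'}{\sigma^5}\frac{G}{\nu'^2}+\frac{\sigma}{\sigma'^5}\frac{G'}{\nu^2}\Big)+dw^e(P')+dw^{e'}(P)+O\big(|t-\tau|^{-1}\big).\]

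\emph{Integration.} The remainder contributes $O(|\log|\delta||)$. The term $dw^e(P')$ is singular only at $\tau$, so its integral can be taken along $\partial\Delta$ and is bounded. The term $dw^{e'}(P)$ is singular only at $\tau'$, so its integral is zero.

For the first term, put $\theta=\sigma'/\sigma$. We have
\[\frac{d}{dt}\theta^3=6\nu\nu'\delta\,\frac{\sigma'}{\sigma^5},\qquad\frac d{dt}\theta^{-3}=-6\nu\nu'\delta\,\frac{\sigma}{\sigma'^5}.\]
So this term has the primitive
\[\Pi=\frac{\mu}{2\nu\nu'\delta}\Big(\theta^3\frac{G}{\nu'^2}-\theta^{-3}\frac{G'}{\nu^2}\Big).\]
At the first arrival at $b$, the value of $\theta$ tends to a square root $\theta_0$ of $\nu'/\nu$, and
\[\delta\,\Pi\longrightarrow\frac{\mu\theta_0}{2\nu\nu'^2}\Big(\frac G\nu-\frac{G'}{\nu'}\Big).\]
The loop $\alpha_0$ changes $\theta$ into $-\theta$, hence $\Pi$ into $-\Pi$. When $\gamma$ enters $\Delta$ for the second time, both $\sigma$ and $\sigma'$ have changed sign. So $\theta$ has its initial value again, and $\alpha_0^{-1}$ changes it into $-\theta$ as well. The two contributions add up, and the proposition holds with $K=-2\mu\theta_0/(\nu\nu'^2)$.
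\end{proof}

\subsection{Directions of the poles}\label{secdirections}

We now show that the vectors found in Proposition~\ref{proppole} span the tangent space $v^\perp$ of $S$.

\begin{proposition}\label{propspan}
Let $\beta\in E$. Assume that every admissible tuple satisfies
\begin{equation}\label{eqrel}
\frac{\xi\cdot\beta_e}{\xi\cdot v_e}=\frac{\xi'\cdot\beta_{e'}}{\xi'\cdot v_{e'}}.
\end{equation}
Then $\beta\in\C v$.
\end{proposition}
\begin{proof}
Fix $e=ij$ and $e'=ik$. We have $C(a,v)=\sum_lm_l\,a_{li}\wedge v_l$. So the last condition of Definition~\ref{defadm} means that
\begin{equation}\label{eqexist}
c+m_j\,\xi\wedge v_j+m_k\,\xi'\wedge v_k\ \in\sum_{l\neq i,j,k}\C^d\wedge v_l.
\end{equation}

\medskip\noindent\textbf{Planar case.}
Take $\xi=xu_+$ and $\xi'=yu_-$. The inequalities of Definition~\ref{defadm} become
\[xy\neq0,\qquad x\,v_{ik}^--y\,v_{ij}^+\neq0.\]
If $n\geq4$, then \eqref{eqexist} always holds. If $n=3$, it defines a line of pairs $(x,y)$, with direction $(m_kv_k^+,m_jv_j^-)$. In this case the equation $\ps vv=0$ gives
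\begin{equation}\label{eqzero}
m_k\,v_k^\pm v_{ik}^\mp=-m_j\,v_j^\pm v_{ij}^\mp.
\end{equation}
So the form $xv_{ik}^--yv_{ij}^+$ takes the value $-m_j\,v_j\cdot v_{ij}\neq0$ on this direction, and the distant points of the line are admissible.

In both cases, \eqref{eqrel} yields
\begin{equation}\label{eqplanar}
\beta_e^-/v_e^-=\beta_{e'}^+/v_{e'}^+
\end{equation}
for all distinct $e,e'$ with a common body. Going twice around a triangle, we see that its six ratios $\beta_e^\pm/v_e^\pm$ are equal. Hence all these ratios are equal, and $\beta\in\C v$.

\medskip\noindent\textbf{At least four bodies in space.}
Choose $l\notin\{i,j,k\}$, identify $\Lambda^3\C^3$ with $\C$, and consider the nonzero linear forms
\[L(\xi)=m_j\,\xi\wedge v_j\wedge v_l,\qquad L'(\xi')=m_k\,\xi'\wedge v_k\wedge v_l.\]
Take generic isotropic vectors $\xi_0,\xi_0'$, and put $\xi=x\xi_0$, $\xi'=y\xi_0'$. Then \eqref{eqexist} holds on the line $xL(\xi_0)+yL'(\xi_0')=-c\wedge v_l$. The distant points of this line are admissible, provided that
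\[\frac{\xi_0\cdot v_e}{\rho_e^2\,L(\xi_0)}\neq-\frac{\xi_0'\cdot v_{e'}}{\rho_{e'}^2\,L'(\xi'_0)}.\]
Now $L(v_j)=0$ while $v_j\cdot v_e\neq0$, and the isotropic vectors span $\C^3$. So the left-hand side is not constant, and the inequality holds generically.

Thus \eqref{eqrel} holds for generic independent choices of $\xi_0$ and $\xi_0'$. Its two sides are therefore equal to one constant $\lambda$, and $\beta_e=\lambda v_e$, $\beta_{e'}=\lambda v_{e'}$. Varying $e$ and $e'$ gives $\beta\in\C v$.

\medskip\noindent\textbf{Three bodies in space.}
Take $u_\pm$ in the plane of the $v_i$, and $u_0$ orthogonal to this plane with $u_0\cdot u_0=1$. Write $c=c_0\,u_+\wedge u_-+u_0\wedge c'$, with $c'$ in the plane. Define $z,z'$ by $m_jzv_j+m_kz'v_k=-c'$. Both are nonzero, because $c\wedge v_j$ and $c\wedge v_k$ are nonzero. The vectors
\[\xi=xu_+-\frac{z^2}{2x}u_-+zu_0,\qquad\xi'=yu_--\frac{z'^2}{2y}u_++z'u_0\]
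are isotropic, and for them \eqref{eqexist} reduces to
\[m_j\Big(xv_j^-+\frac{z^2v_j^+}{2x}\Big)-m_k\Big(yv_k^++\frac{z'^2v_k^-}{2y}\Big)=-c_0.\]
This curve has a branch on which $x,y\to\infty$ and $x/y\to m_kv_k^+/(m_jv_j^-)$. As in the planar case, its distant points are admissible, and in the limit \eqref{eqrel} gives \eqref{eqplanar}. So the planar part of $\beta$ is a multiple of $v$. After subtracting it, we have $\beta_e=b\,u_0$ and $\beta_{e'}=b'u_0$, and \eqref{eqrel} reads
\[zb=z'b'\,\nu/\nu'.\]
By \eqref{eqzero}, the limit of $\nu/\nu'$ along the branch is
\[R=\frac{m_kv_k^+v_{ij}^-}{m_jv_j^-v_{ik}^+}=-\frac{v_j^+(v_{ij}^-)^2}{v_j^-\,v_{ik}^+v_{ik}^-}.\]
Exchanging $u_+$ and $u_-$ gives a second admissible family, with the same $z,z'$ and another limit $R^*$. We have
\[\frac{R}{R^*}=\Big(\frac{v_j^+v_{ij}^-}{v_j^-v_{ij}^+}\Big)^2\neq1,\]
since $v_j\cdot v_{ij}$ and $v_j\wedge v_{ij}$ are nonzero. Hence $b=b'=0$, which finishes the proof.
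\end{proof}

\subsection{Subspaces of finite codimension}

We call a holomorphic $1$-form on an open subset of $B\subset N_0$ \emph{basic} if it is the pull-back of a $1$-form on an open subset of $S$.

\begin{lemma}\label{lembasic}
A basic form that annihilates a subspace of finite codimension in $\gC$ is zero.
\end{lemma}
\begin{proof}
Let $\omega$ be such a form. The space of functions $W=\omega(\gC)$ is finite dimensional. It is stable under the $T_e$, because $T_e(\omega(X))=\omega([T_e,X])$. Fix a point $(a,v)$ of the domain, and take the germs at $a$ of the restrictions of these functions to $A_v$. By Lemma~\ref{lemtransl}, they form a finite dimensional space stable under all partial derivatives. They thus solve a linear system with constant coefficients, and extend to entire functions on $A_v$.

Write $\omega=\ps\beta{dv}$ at $v$, with $\beta\in E$. By Lemma~\ref{lemfork}, the function $\ps\beta Z$ extends to an entire function on $A_v$, for every fork at $a$. Given an admissible tuple, join $a$ to the path of Proposition~\ref{proppole} inside $A_v^{e,e'}$, and carry the fork of that proposition back to $a$. We find that $\ps\beta{Z(a(s),v)}$ is bounded as $s\to0$. Proposition~\ref{proppole} then gives \eqref{eqrel}. By Proposition~\ref{propspan}, $\beta\in\C v$, so $\omega$ vanishes at $v$.
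\end{proof}

\begin{proposition}\label{propcodim}
A holomorphic $1$-form on an open subset of $B$ that annihilates a subspace of finite codimension in $\gC$ is zero.
\end{proposition}
\begin{proof}
Consider spans over the field of meromorphic functions on $B$. Among the subspaces of finite codimension in $\gC$, choose $\g'$ whose span $\Sp$ has minimal dimension. We must show that this dimension is $\ell=\dim B$.

Let $X\in\gC$ or $X=T_0$. By \eqref{eqcommute}, $[X,\gC]\subset\gC$ in both cases. So the fields $Y\in\g'$ with $[X,Y]\in\g'$ form a subspace of finite codimension. By minimality it spans $\Sp$, and therefore $[X,\Sp]\subset\Sp$. In particular $\Sp$ is involutive, and its annihilator $\Sp^\perp$ is stable under the Lie derivatives along $T_0$ and the $T_e$.

Assume $\Sp^\perp\neq0$. By Lemma~\ref{lemtransl}, there are local coordinates $(b,s)$ on $N_0$ such that the $s_j$ are coordinates on $S$ and each $\partial/\partial b_i$ is one of the $T_e$. Take the reduced echelon basis of $\Sp^\perp$ with respect to $(db_1,db_2,\dots,ds_1,ds_2,\dots)$, and restrict to a small polydisc where it is holomorphic. Let $\omega$ be an element of this basis.

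The Lie derivative of $\omega$ along $\partial/\partial b_i$ belongs to $\Sp^\perp$, and its coefficients at the pivots are zero. So it vanishes, and the coefficients of $\omega$ depend only on $s$. If the pivot of $\omega$ were some $ds_j$, then $\omega$ would be basic, contrary to Lemma~\ref{lembasic}. So all pivots are among the $db_i$.

It follows that $d\omega$ involves only the differentials of the non-pivot coordinates. These restrict to a coframe of $\Sp$, and $d\omega$ vanishes on $\Sp$ by involutivity. Hence $d\omega=0$.

Let $T$ be $T_0$ or one of the $T_e$. The function $\omega(T)$ depends only on $s$, and its differential is the Lie derivative of $\omega$ along $T$. This is a basic element of $\Sp^\perp$, so it is zero by Lemma~\ref{lembasic}. Thus $\omega(T_0)$ and the $\omega(T_e)$ are constants. By \eqref{eqT0},
\[m\,\omega(T_0)=\sum_{i<j}m_im_j\,\omega(T_{ij})\,\rho_{ij}^3.\]
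Lemma~\ref{lemindep} gives $\omega(T_e)=0$ for all $e$. This is absurd, since $\omega$ takes the value $1$ on the field $\partial/\partial b_i$ corresponding to its pivot.
\end{proof}

\section{Case of a small nonzero coupling}\label{seclimit}

The iterates of a monodromy map approximate the flow of a limit field in real time only. We therefore start by drawing two real consequences from Proposition~\ref{propcodim}. Both use the same remark: for $y_0\in B$, the elements of $\g$ that vanish at $y_0$ to a given order have finite codimension in $\g$, so their complex span has finite codimension in $\gC$.

\subsection{Real orbits and invariant forms}

\begin{lemma}\label{lemreal}
There is a ball $B'\subset B$ such that $\{X(y)\mid X\in\g\}=\C^\ell$ for all $y\in B'$.
\end{lemma}
\begin{proof}
Take an open set on which the real dimension of this space is maximal, and assume that this dimension is less than $2\ell$. Near a point $y_0$ of this set, there is then a real analytic, nowhere zero, complex linear form $\lambda(y,\bar y)$ with $\operatorname{Re}\lambda(X)=0$ for all $X\in\g$. The identity
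\[\lambda(y,\bar y)\,X(y)+\overline{\lambda(y,\bar y)}\;\overline{X(y)}=0\]
is an identity of convergent power series, so $y$ and $\bar y$ may be treated as independent variables. Set the second variable equal to $\bar y_0$. We find that the nonzero holomorphic form $\lambda(y,\bar y_0)$ annihilates every $X\in\g$ with $X(y_0)=0$. This contradicts Proposition~\ref{propcodim}.
\end{proof}

\begin{lemma}\label{lemform}
Let $\Theta$ be a closed real analytic $(1,1)$-form on $B'$ whose Lie derivative along $X+\overline X$ vanishes for all $X\in\g$. Then $\Theta=0$.
\end{lemma}
\begin{proof}
Write $\Theta=\sum\Theta_{jk}(y,\bar y)\,dy_j\wedge d\bar y_k$, and fix $y_0\in B'$. Near $y_0$, the holomorphic forms $\omega_k=\sum_j\Theta_{jk}(y,\bar y_0)\,dy_j$ are closed, because $\partial\Theta=0$.

Let $X\in\g$ vanish at $y_0$ together with its first derivatives. In the identity $\mathcal L_X\Theta+\mathcal L_{\overline X}\Theta=0$, set the variable $\bar y$ equal to $\bar y_0$. The second term disappears, and we get $\mathcal L_X\omega_k=0$. So $\omega_k(X)$ is constant, and it is zero since $X(y_0)=0$. By Proposition~\ref{propcodim}, $\omega_k=0$ for all $k$. Hence $\Theta$ vanishes at $y_0$.
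\end{proof}

\subsection{Invariant hypersurfaces}

We use two classical facts.
\begin{itemize}
\item \emph{The Chow--Rashevskii theorem} \cite[Ch.~2]{Montgomery}. Suppose that a family of smooth vector fields on a connected manifold generates a Lie algebra spanning every tangent space. Then any two points are joined by a finite chain of integral curves of the family, followed in either direction.
\item \emph{Lelong's theorem and weak compactness} \cite[Ch.~III]{Demailly}. Integration over a hypersurface $Y$ of a ball defines a closed positive $(1,1)$-current $[Y]$, whose mass measure is the locally finite area measure of $Y$. A sequence of closed positive currents with locally bounded masses has a subsequence converging weakly to a closed positive current.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thhyp}]
Let $B''$ be a ball with closure in $B'$. We claim that, for $\eps$ small, no invariant hypersurface of $N_\eps$ meets $B''$. As $N_\eps$ is isomorphic to $N(h,c)$, this proves the theorem. Suppose on the contrary that, along a sequence $\eps\to0$, there are invariant hypersurfaces $Y_\eps$ meeting $B''$. Let $\mu_\eps$ be their area measures in $B'$. Note that $0<\mu_\eps(B'')<\infty$.

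Let $X$ be a limit field, with $g_{\gamma,\eps}=\mathrm{id}+\eps^pX+O(\eps^{p+1})$. Suppose that the trajectory of a point under $X$ stays in $B'$ during the real time interval $[0,s]$. By the convergence of Euler's method, the iterate of order $\lfloor s/\eps^p\rfloor$ of $g_{\gamma,\eps}$ converges to the time $s$ flow of $X$, uniformly near this point. Now take inverses and compositions. If a germ $\varphi$ is a finite composition of real time flows of limit fields in $B'$, then, on a fixed neighbourhood of its source, it is a uniform limit of biholomorphisms $\varphi_\eps$ with $\varphi_\eps^{-1}(Y_\eps)=Y_\eps$. The derivatives converge too, by Cauchy's estimates.

By Lemma~\ref{lemreal} and the Chow--Rashevskii theorem, every point of $B'$ is sent into $B''$ by such a germ. So it has a neighbourhood $V$ with $\mu_\eps(V)\leq K_V\,\mu_\eps(B'')$ for small $\eps$, where $K_V$ does not depend on $\eps$. The currents $[Y_\eps]/\mu_\eps(B'')$ therefore have locally bounded masses in $B'$. A subsequence converges to a closed positive current $\Theta$. Its mass on $\overline{B''}$ is at least $1$, so $\Theta\neq0$.

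Let $\varphi$ and $\varphi_\eps$ be as above, and let $\psi$ be a test form with small support near the target of $\varphi$. The forms $\psi$ and $\varphi_\eps^*\psi$ have the same integral over $Y_\eps$. Moreover $\varphi_\eps^*\psi$ tends uniformly to $\varphi^*\psi$, with supports in a fixed compact set. Hence $\Theta$ is invariant under $\varphi$. Thus $\mathcal L_{X+\overline X}\Theta=0$ for all limit fields $X$, and then for all $X\in\g$.

Near any point of $B'$, choose $2\ell$ elements of $\g$ that form a real frame. The corresponding equations express all first derivatives of the coefficients of $\Theta$ linearly in terms of these coefficients, so $\Theta$ is smooth. It is then obtained from its value at the point by transport along the composed flows of the frame, so it is real analytic. Lemma~\ref{lemform} gives $\Theta=0$, a contradiction.
\end{proof}

\section{Applications to classical questions of integrability}\label{secappli}

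\subsection{The theorem of Bruns}\label{secbruns}

\begin{proof}[Proof of Theorem~\ref{thfull}]
Let $\M'$ be the dense open subset of $\M$ on which $I$ is a submersion. The fibres of $I$ in $\M'$ are the manifolds $N(h,c)\times\C$. By Lemma~\ref{lemconnected}, they are all nonempty and connected.

Let $F$ be a meromorphic first integral. By Theorem~\ref{thlevel}, it is constant on each fibre that is not contained in its polar set and satisfies $(n,d,c)\neq(3,3,0)$. So the derivatives of $F$ along the fibres vanish on a dense set, hence identically. Near each $x\in\M'$, we thus have $F=\Phi_x\circ I$ for a unique meromorphic germ $\Phi_x$ at $I(x)$. This germ is locally constant as $x$ moves in a fibre, so it depends only on $I(x)$. These germs define $\Phi$.
\end{proof}

The theorem extends to integrals with finitely many branches. For algebraic $F$, the next statement gives back Bruns' conclusion that $F$ depends only on the classical integrals.

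\begin{corollary}
Let $F$ be a germ of holomorphic first integral that is algebraic over the field of meromorphic functions on $\M$. Then $F$ is algebraic over the subfield of functions $\Phi\circ I$. If $F$ is instead a germ of first integral on $N(h,c)\times\C$, algebraic over the meromorphic functions of this manifold, and $(n,d,c)\neq(3,3,0)$, then $F$ is constant.
\end{corollary}
\begin{proof}
Differentiate the monic minimal equation of $F$ along the motion. This gives an equation of lower degree, which must be trivial. So the coefficients of the minimal equation are first integrals, and Theorem~\ref{thfull} or Theorem~\ref{thlevel} applies to them.
\end{proof}

\subsection{Reduced systems}

Fixing $C=c$ and dividing by the rotations that preserve $c$ gives the reduced problem. In the plane it has $2n-3\geq3$ degrees of freedom. A meromorphic integral on one of its energy levels pulls back to a first integral on $N(h,c)$. Theorem~\ref{thlevel} therefore has the following consequence, which includes the case $h=c=0$ excepted in \cite{MPC}.

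\begin{corollary}
For all $n\geq3$, all positive masses and all $(h,c)$, the reduced planar $n$-body problem has no nonconstant meromorphic first integral on the energy level $h$. In particular, it is meromorphically Liouville integrable on no such level.
\end{corollary}

\subsection{Coulomb systems}

The only property of the coupling constants used above is that they are nonzero. For charges $z_1,\dots,z_n$, we may thus take $\kappa_{ij}=-z_iz_j$.

\begin{corollary}
Theorems~\ref{thlevel} and~\ref{thfull} hold for $n\geq3$ particles with arbitrary positive masses and nonzero charges under Coulomb's law. In particular, they hold for every classical atom with a nucleus of finite mass and at least two electrons.
\end{corollary}

\end{document}
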